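\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bbm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\hK}{\widehat K}
\newcommand{\one}{\mathbbm 1}
\newcommand{\mass}[1]{[\![#1]\!]}
\renewcommand{\epsilon}{\varepsilon}

\title[BBM in a periodic environment with walls]{Branching Brownian motion in a periodic environment with walls:\\ a continuum of Bramson corrections}
\author{Claude}
\date{Autonomous unpublished manuscript}

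\begin{document}

\begin{abstract}
We consider Branching Brownian motion in $\R^d$ with a periodic branching rate, killed on the boundary of a convex polyhedral cone, together with the associated F-KPP equation. In the whole space, the coefficient of Bramson's logarithmic correction is known to be insensitive to the periodic medium. We show that this universality breaks down along a wall. In the half-plane the coefficient is $1+\pi/\theta$, where the angle $\theta$ depends on the medium, and every number larger than $2$ occurs. Fronts running in opposite directions along the wall have the same speed but, in general, different coefficients. For every dimension, periodic rate and polyhedral cone, we prove that the centered maximum in almost every direction is asymptotically a randomly shifted Gumbel variable, and that solutions with compactly supported data converge to a single wave in every direction. The coefficient is determined by the principal eigenvalue of a spherical polytope. For the F-KPP equation, the same holds with no killing, at the interface between two periodic media.
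\end{abstract}

\maketitle

\section{Introduction}

In Branching Brownian motion (BBM), particles diffuse and split in two independently of one another. For unit branching rate on the line, Bramson~\cite{Bramson} proved that the rightmost position converges in law after subtracting $\sqrt2t-\frac3{2\sqrt2}\log t$, and Lalley and Sellke~\cite{LS} showed that the limit is a Gumbel variable with a random shift. By McKean's representation~\cite{McKean}, this also locates the front of the F-KPP equation. For compactly supported data in $\R^d$ the coefficient $\frac32$ becomes $\frac{d+2}2$, as found by G\"artner~\cite{Gartner}; see~\cite{RRR} for convergence to a wave.

A periodic branching rate changes the speed of the front and its decay rate, but it does not change these two coefficients. On the line, Hamel, Nolen, Roquejoffre and Ryzhik~\cite{HNRR} located the front up to $O(1)$, with coefficient $\frac32$. Lubetzky, Thornett and Zeitouni~\cite{LTZ} then found the limit law of the maximum, which involves a periodic function of the centering. In $\R^d$, Shabani~\cite{Shabani} located the front up to $O(1)$ in every direction, with coefficient $\frac{d+2}2$ for every periodic medium; see~\cite{HW} for recent work on lattices. Other coefficients are known to arise when periodicity is abandoned, for instance with slowly decaying perturbations~\cite{Ducrot} or with rates that are random in time~\cite{MM}.

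Less is known about fronts that run along a boundary. For the homogeneous equation in a half-space with absorbing wall, H.~Berestycki and Graham~\cite{BG} found the speed and constructed traveling waves. J.~Berestycki, Graham, Kim and Mallein~\cite{BGKM} proved that the slowest wave is unique and represented it through BBM, deferring the question of convergence to it. We are not aware of earlier results on the logarithmic correction when a periodic medium meets a wall. We determine it here, along with the limit law, and find that it is not universal.

Let $g\in C^1(\R^d)$ be strictly positive and $\Z^d$-periodic, and let
\[
K=\{x\in\R^d:\ n_i\cdot x>0\text{ for all }i\}
\]
be a nonempty cone defined by finitely many nonzero vectors $n_i$ (possibly none). Under $\P^x$, the BBM starts from one particle at $x\in K$. A particle at $y$ splits in two at rate $g(y)$, and particles are killed on $\partial K$. We write $\cN_t$ for the set of particles alive at time $t$ and $X_t^{(v)}$ for their positions. The corresponding F-KPP equation is
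\begin{equation}\label{eq:kpp}
\partial_tu=\tfrac12\Delta u+g(x)\,u(1-u)\ \text{ in }K,\qquad u=0\ \text{ on }\partial K.
\end{equation}

To state the results we need the speed and the new exponent. For $\lambda\in\R^d$, let $\gamma(\lambda)$ and $\psi_\lambda$ be the principal eigenvalue and the periodic eigenfunction of
\begin{equation}\label{eq:eigen}
\tfrac12\Delta\psi+\lambda\cdot\nabla\psi+\big(\tfrac12|\lambda|^2+g\big)\psi=\gamma(\lambda)\psi,\qquad \min\psi=1.
\end{equation}
The function $\gamma$ is analytic and even, its Hessian is positive definite, and $\min g\le\gamma(\lambda)-\frac12|\lambda|^2\le\max g$ (see Section~\ref{sec:tilt}). Hence the asymptotic shape of Freidlin and G\"artner~\cite{FG},
\[
\cW=\{w\in\R^d:\ \lambda\cdot w\le\gamma(\lambda)\text{ for all }\lambda\},
\]
is a smooth, strictly convex, symmetric neighborhood of $0$. For $w\in\partial\cW$, the unique $\lambda=\lambda(w)$ with $\nabla\gamma(\lambda)=w$ is an outer normal to $\cW$ at $w$, and $\lambda\cdot w=\gamma(\lambda)>0$.

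Let $w\in\partial\cW$ be such that $w$ or $-w$ lies in $\overline K$. With $\lambda=\lambda(w)$ and $I=\{i:n_i\cdot w=0\}$, put
\[
\Sigma=D^2\gamma(\lambda),\qquad \hK=\{z: n_i\cdot z>0\text{ for }i\in I\},\qquad \cC_w=\hK\cap\{z:\lambda\cdot z<0\}.
\]
Up to a constant factor, there is exactly one positive homogeneous solution $h_w$ of $\nabla\cdot(\Sigma\nabla h)=0$ in $\cC_w$ that vanishes on $\partial\cC_w$. We extend it by zero and denote its degree by $p(w)\ge1$. Thus $p(p+d-2)$ is the principal Dirichlet eigenvalue of the spherical polytope cut out by $\Sigma^{-1/2}\cC_w$. If $I=\emptyset$ then $p(w)=1$. If $w$ lies in a single wall, with normal $n$, then
\begin{equation}\label{eq:theta}
p(w)=\frac\pi{\theta(w)},\qquad \cos\theta(w)=\frac{n\cdot\Sigma\lambda}{\sqrt{(n\cdot\Sigma n)(\lambda\cdot\Sigma\lambda)}}\,.
\end{equation}

Our first result concerns $M_t=\max_{v\in\cN_t}e\cdot X_t^{(v)}$ (with $\max\emptyset=-\infty$), where $e$ is a unit vector such that $e\cdot x>0$ for some $x\in K$. The function $x\mapsto e\cdot x$ has a unique maximizer $w$ on $\cW\cap\overline K$, which lies in $\partial\cW$. Put $v^*=e\cdot w$ and $\lambda^*=\gamma(\lambda(w))/v^*$. By Lagrange's condition,
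\begin{equation}\label{eq:kkt}
\lambda(w)=\lambda^*e+\sum_{i\in I}\mu_in_i\qquad\text{for some }\mu_i\ge0.
\end{equation}
We call $e$ \emph{nondegenerate} if the $\mu_i$ can all be taken positive. The other directions lie in finitely many sets of dimension at most $d-2$. For a half-space, $e$ is degenerate only if the maximizer over all of $\cW$ lies exactly in the wall.

\begin{maintheorem}\label{thm:law}
Let $e$ be nondegenerate, let $k=1+\dim\operatorname{span}\{n_i:i\in I\}$, and set
\[
m_t=v^*t-\frac{p(w)+k/2}{\lambda^*}\log t.
\]
There are a continuous $\Z^d$-periodic function $\alpha>0$ and a random variable $\Theta$, finite and almost surely positive on the event of survival, such that with $\nu(m)=\alpha(mw/v^*)$,
\[
\lim_{t\to\infty}\Big|\P^x(M_t\le m_t+y)-\E^x\Big[\exp\big(-\Theta\,\nu(m_t+y)e^{-\lambda^*y}\big)\Big]\Big|=0
\]
for all $x\in K$ and $y\in\R$. The variable $\Theta$ is the limit in probability of
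\begin{equation}\label{eq:Theta}
\Theta_t=\sum_{v\in\cN_t}\psi_\lambda\big(X_t^{(v)}\big)\,h_w\big(X_t^{(v)}-wt\big)\,e^{\lambda\cdot(X_t^{(v)}-wt)},\qquad\lambda=\lambda(w).
\end{equation}
\end{maintheorem}

For $K=\R$ this is the main theorem of~\cite{LTZ}. When the maximum is attained along a single wall, the coefficient $p(w)+k/2$ equals $1+\pi/\theta(w)$ in every dimension. The next result, for the F-KPP equation, has no exceptional directions.

\begin{maintheorem}\label{thm:wave}
Let $w\in\partial\cW\cap\overline K$, $\lambda=\lambda(w)$, $\gamma=\gamma(\lambda)$ and $p=p(-w)$.
\begin{enumerate}
\item Equation~\eqref{eq:kpp}, with $\hK$ in place of $K$, has a unique solution $0\le U\le1$ defined for all $t\in\R$ such that, uniformly in $t$,
\[
U(t,x)=\psi_{-\lambda}(x)\,e^{-\lambda\cdot z}\big(h_{-w}(z)+o(|z|^p)\big)\qquad\text{as }z=x-wt\to\infty.
\]
It is pulsating: $U(t,x+j)=U(t-\lambda\cdot j/\gamma,x)$ for all $j\in\Z^d$ with $\hK+j=\hK$.
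\item Let $u$ solve~\eqref{eq:kpp} with data $0\le u_0\le1$ of bounded support, not almost everywhere zero. There is $s_\infty\in\R$ such that, with
\[
\tau(t)=t-\frac{p+d/2}{\gamma}\log t+s_\infty,
\]
we have $u(t,x)-U(\tau(t),x)\to0$ as $t\to\infty$, uniformly for bounded $x-w\tau(t)$. For $x_0\in K$ and all small $\ell>0$, $\sup\{r\geq0:u(t,x_0+rw)\ge\ell\}=\tau(t)+O(1)$.
\end{enumerate}
\end{maintheorem}

In directions interior to $K$ we have $p=1$, which is Shabani's coefficient. For constant $g$ and a single wall, $\Sigma\lambda=w$ is parallel to the wall, so $\theta=\pi/2$. The new phenomenon needs both the wall and the periodicity. It already occurs for the one-dimensional environments of~\cite{HNRR,LTZ}, viewed as layered media in the plane.

\begin{maintheorem}\label{thm:angle}
Let $K$ be a half-plane in $\R^2$, and let $\pm w$ be the two points of $\partial\cW\cap\partial K$.
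\begin{enumerate}
\item For every $g$, we have $1/p(w)+1/p(-w)=1$.
\item If $g$ is a nonconstant function of $x_1$ alone, then $p(w)=2$ if and only if $\partial K$ is a coordinate axis.
\item Every number in $(1,\infty)$ equals $p(w)$ for some half-plane and some rate $g(x)=A+B\cos(2\pi x_1)$ with $A>B\ge0$.
\end{enumerate}
\end{maintheorem}

So the coefficient in Theorems~\ref{thm:law} and~\ref{thm:wave} takes every value in $(2,\infty)$ in the half-plane, and arbitrarily weak oblique layers move it off its homogeneous value $3$. Moreover, the two fronts along the wall then drift logarithmically out of step, although the linearized equation is self-adjoint and their speeds agree. Theorem~\ref{thm:soft} shows that killing is not essential for this.

The mechanism is simple. The ancestor of an extremal particle fluctuates about the line $t\mapsto wt$ like a Brownian motion with covariance $\Sigma$. It must avoid the wall, and it must also stay behind Bramson's barrier $\lambda\cdot(x-wt)=0$. Periodicity correlates these two constraints, and the probability of meeting both is governed by the exit exponent of the cone $\cC_w$.

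The proof rests on a single estimate: over a time $T$, the suitably normalized solution follows the Dirichlet heat flow in $\cC_w$ up to a relative error $T^{-\eta}$. These errors are summable over geometric scales. We iterate the estimate forward from the initial data and backward from the front, and match the two results. No second moment computation is needed. Three ingredients are adapted from earlier work. The use of absorbing barriers at distance $\pm T^\delta$, and of matching in the diffusive zone, is due to Nolen, Roquejoffre and Ryzhik~\cite{NRR}. The comparison with Brownian motion in enlarged and shrunken cones is modeled on Denisov and Wachtel~\cite{DW}. Iteration across scales is a standard device in homogenization~\cite{AL}.

Section~\ref{sec:prelim} sets up the change of measure and proves the one-scale estimate, using a local limit theorem that is proved in Appendix~\ref{app}. Section~\ref{sec:edge} contains the two iterations. The main results are deduced in Section~\ref{sec:proofs}, and Section~\ref{sec:ext} treats interfaces without killing.

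\section{Preliminaries}\label{sec:prelim}

Constants $C,c>0$ may change from line to line, and do not depend on times or starting points. We will use the discrete Gronwall inequality: if $x_m\le A+\sum_{j<m}\epsilon_jx_j$ for all $m$, with nonnegative terms, then $x_m\le A\exp(\sum_j\epsilon_j)$.

\subsection{The Many-to-One Lemma and the tilted diffusion}\label{sec:tilt}
The function $\gamma$ is analytic by perturbation theory~\cite{Kato}. It is even because the operators in~\eqref{eq:eigen} for $\pm\lambda$ are adjoint. The bounds on $\gamma(\lambda)-\frac12|\lambda|^2$ follow by evaluating~\eqref{eq:eigen} at the extrema of $\psi$.

Fix $\lambda$, and write $\gamma=\gamma(\lambda)$, $\psi=\psi_\lambda$, $w=\nabla\gamma(\lambda)$ and $\Sigma=D^2\gamma(\lambda)$. Under $\bP^x$, let $Y$ solve
\[
dY_t=\big(\lambda+\nabla\log\psi(Y_t)\big)\,dt+dB_t,\qquad Y_0=x,
\]
where $B$ is a standard Brownian motion. As in~\cite[\S2]{LTZ}, the Many-to-One Lemma and Girsanov's formula give, for path functionals $H\ge0$,
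\begin{equation}\label{eq:mto}
\E^x\sum_{v\in\cN_t}\psi\big(X_t^{(v)}\big)e^{\lambda\cdot X_t^{(v)}-\gamma t}H\big(X^{(v)}\big)=\psi(x)e^{\lambda\cdot x}\,\bE^x\big[H(Y);\,Y_{[0,t]}\subset K\big].
\end{equation}
For $\xi\in\R^d$, the process $(\psi_{\lambda+\xi}/\psi)(Y_t)\exp\{\xi\cdot Y_t-(\gamma(\lambda+\xi)-\gamma)t\}$ is a martingale. Doob's inequality with bounded $\xi$ shows that $R_t=\sup_{r\le t}|Y_r-x-wr|$ satisfies
\begin{equation}\label{eq:tail}
\bP^x(R_t>a)\le Ce^{-c\min(a^2/t,\,a)},\qquad \bE^xe^{R_t/\sqrt t}\le C\qquad(t\ge1).
\end{equation}

Let $\varrho\propto\psi_\lambda\psi_{-\lambda}$ be the invariant probability density of $Y$ modulo $\Z^d$. It is convenient to flatten $\varrho$ by the Knothe--Rosenblatt map. Let $\varrho_j(x_1,\dots,x_j)$ be the marginal density of the first $j$ coordinates, with $\varrho_0=1$, and put
\[
\Phi_j(x)=\int_0^{x_j}\frac{\varrho_j(x_1,\dots,x_{j-1},s)}{\varrho_{j-1}(x_1,\dots,x_{j-1})}\,ds.
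\]
Then $\Phi$ is a homeomorphism of $\R^d$ that preserves each unit lattice cube and sends $\varrho(x)\,dx$ to Lebesgue measure, and $\Phi(x)-x$ is periodic.

\begin{lemma}\label{lem:llt}
The matrix $\Sigma$ is positive definite. For $t\ge1$ and $x\in\R^d$, the law of $\Phi(Y_t)$ under $\bP^x$ is within total variation distance $Ct^{-1/3}$ of the Gaussian law with mean $\Phi(x)+wt$ and covariance $t\Sigma$.
\end{lemma}

From now until the proof of Theorem~\ref{thm:angle}, $w\in\partial\cW$ is such that $w$ or $-w$ lies in $\overline K$, and $\lambda=\lambda(w)$, so that $\lambda\cdot w=\gamma$. We drop $w$ from $\cC_w$, $h_w$ and $p(w)$. Note that $K\subset\hK=\hK+\R w$, and that
\begin{equation}\label{eq:local}
\text{if }\pm w\in\overline K,\text{ then }K\text{ and }\hK\text{ coincide within distance }cs\text{ of }\pm ws,\text{ for all }s>0.
\end{equation}

\subsection{Brownian motion in the cone}
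Let $W$ be a Brownian motion with covariance $\Sigma$. Norms, orthogonality and Lebesgue measure will now refer to the Euclidean structure in which $W$ is standard, while the dot keeps its meaning. Let $Q_t$ be the semigroup of $W$ killed on leaving $\cC$. Since $h$ is harmonic in $\cC$, continuous and of polynomial growth, $Q_th=h$.

Let $F$ be a linear subspace with $\cC+F=\cC$, possibly $\{0\}$, and let $k$ be its codimension. Write $z=z'+z''$ with $z'\in F^\perp$ and $z''\in F$. Then $h(z)=h(z')$, and $Q_t$ has kernel $q_t(z',\zeta')\phi_t(z''-\zeta'')$. Here $q_t$ is the Dirichlet heat kernel of $\cC'=\cC\cap F^\perp$, and $\phi_t$ is the heat kernel of $F$. Put
\[
G_t(z)=t^{-p-k/2}h(z)e^{-|z'|^2/2t},
\]
and observe that $t^{(p+k)/2}\|G_t\|_\infty$ is a positive constant.

\begin{lemma}\label{lem:cone}
There is $c_0>0$ such that, for $z,\zeta\in F^\perp$,
\begin{gather}
q_t(z,\zeta)\le Ct^{-k/2}\min\big(1,|z||\zeta|/t\big)^pe^{-|z-\zeta|^2/2t}\le Ct^{-(p+k)/2}|\zeta|^p,\label{eq:qupper}\\
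\lim_{t\to\infty}t^{(p+k)/2}\sup_z\big|q_t(z,\zeta)-c_0G_t(z)h(\zeta)\big|=0.\label{eq:qlimit}
\end{gather}
\end{lemma}

\begin{proof}
For $k=1$ this follows from the reflection principle. For $k\ge2$, let $(\kappa_j,\varphi_j)$ be the Dirichlet eigenpairs of the spherical section of $\cC'$, and let $a_j=\sqrt{\kappa_j+(k/2-1)^2}$. By~\cite[Lemma~1]{BS},
\[
q_t(z,\zeta)=\frac{e^{-(|z|^2+|\zeta|^2)/2t}}{t\,(|z||\zeta|)^{k/2-1}}\sum_{j\ge1}I_{a_j}\Big(\frac{|z||\zeta|}t\Big)\varphi_j\Big(\frac z{|z|}\Big)\varphi_j\Big(\frac\zeta{|\zeta|}\Big),
\]
where $I_a$ is the modified Bessel function. We have $a_1=p+k/2-1<a_2$, $a_j\ge cj^{1/(k-1)}$ and $\|\varphi_j\|_\infty\le Ca_j^k$. Also $I_a(s)=(1+O(s^2))(s/2)^a/\Gamma(a+1)$, uniformly in $a\ge0$ and $s\le1$. Hence the sum is $O(s^{a_1})$ for $s=|z||\zeta|/t\le1$, and the terms with $j\ge2$ contribute $o(s^{a_1})$ as $s\to0$.

This gives the first bound in~\eqref{eq:qupper} when $s\le1$; for $s>1$ use the free kernel. The second bound is clear if $|\zeta|\ge\sqrt t$, and otherwise follows from $|z|\le\sqrt t+|z-\zeta|$. Finally, \eqref{eq:qlimit} follows from the first term of the series when $|z|\le R\sqrt t$, and from~\eqref{eq:qupper} when $|z|>R\sqrt t$, on letting $R\to\infty$.
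\end{proof}

We record two consequences. Let $\mass f$ be the infimum of $\int_{F^\perp}|z'|^p\bar f(z')\,dz'$ over measurable $\bar f$ with $|f(z)|\le\bar f(z')$ for all $z$. Then~\eqref{eq:qupper} gives
\begin{equation}\label{eq:smooth}
\|Q_tf\|_\infty\le Ct^{-(p+k)/2}\mass f.
\end{equation}
Next, for $q\in\{p,p+1\}$ and $T\ge1$, define
\[
\omega_{T,q}(z)=T^{p/2}\big(1+|z|/\sqrt T\big)^q,\qquad \|f\|_T=\sup_z|f(z)|/\omega_{T,p+1}(z).
\]
For $S\ge2T$, \eqref{eq:qupper} with $F=\{0\}$ bounds $Q_{S-T}\omega_{S,q}(z)$ by $C|z|^p$ if $|z|\le\sqrt S$, and by $CS^{(p-q)/2}|z|^q$ otherwise. Therefore
\begin{equation}\label{eq:weight}
Q_{S-T}\,\omega_{S,q}\le C\omega_{T,q}\qquad(S\ge2T).
\end{equation}

\subsection{Barrier estimates}
Let $\Omega$ be $K$ or $\hK$. A \emph{solution in $\Omega$} is a $[0,1]$-valued solution of~\eqref{eq:kpp} in that domain, with measurable initial data, extended by zero outside $\Omega$. Its \emph{normalization} is
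\[
V(t,x)=\frac{u(t,x)}{\psi(x)e^{\lambda\cdot(x+wt)}}.
\]
For stopping times $\tau$ such that $t-\tau$ does not precede the initial time, the Feynman--Kac formula reads
\begin{equation}\label{eq:fk}
V(t,x)=\bE^x\Big[V(t-\tau,Y_\tau)\,e^{-\int_0^\tau g(Y_r)u(t-r,Y_r)\,dr};\ Y_{[0,\tau]}\subset\Omega\Big].
\end{equation}
The difference $V_1-V_2$ of two normalized solutions in $\Omega$ satisfies the same identity, with $u_1+u_2$ in place of $u$.

Call a function $V\ge0$ on a time interval \emph{admissible} if
\begin{enumerate}
\item[(A1)] $V(t,x)\le\bE^xV(t-\tau,Y_\tau)$ for all bounded stopping times $\tau$ with $t-\tau$ in the interval;
\item[(A2)] $V(t,x)=0$ for $x\notin\hK$, and $V(t,x)\le e^{-\lambda\cdot(x+wt)}$ when $\lambda\cdot(x+wt)\ge0$.
\end{enumerate}
Normalized solutions are admissible, and so is $|V_1-V_2|$ for two solutions in the same domain. We view any such function in the moving frame, through the \emph{profile} $f_t$ defined by
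\[
f_t\big(\Phi(x)+wt\big)=V(t,x).
\]

Suppose that $u^K$ and $u^{\hK}$ are solutions in $K$ and $\hK$ whose data at time $s$ agree on $K$, and that $V^{\hK}(s,\cdot)\le N$. Then $V^{\hK}\le N$ at later times, by (A1). Applying the Feynman--Kac formula to the difference, up to the exit time from $K$, gives
\begin{equation}\label{eq:locality}
0\le V^{\hK}(t,x)-V^K(t,x)\le N\,\bP^x\big(Y_{[0,t-s]}\text{ meets }\hK\setminus K\big).
\end{equation}

The following lemma is the one-scale estimate. Throughout, $\eta=1/64$.

\begin{lemma}\label{lem:scale}
Let $T\ge1$, $q\ge0$ and $\rho(z)=(1+|z|/\sqrt T)^q$. Let $V$ be admissible on $[t-T,t]$, with $f_{t-T}\le N\rho$. Then for $z=\Phi(x)+wt$,
\begin{equation}\label{eq:upper}
f_t(z)\le Q_Tf_{t-T}(z)+CNT^{-\eta}\rho(z)+e^{-T^{1/4}}.
\end{equation}
Suppose in addition that $V$ is a normalized solution in $\Omega$, and that on the tube $\{(t-r,y):0\le r\le T,\ |y-x-wr|\le T^{2/3}\}$ the sets $\Omega$ and $\hK$ coincide and $V\le AT^p$. Then
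\begin{equation}\label{eq:lower}
f_t(z)\ge Q_Tf_{t-T}(z)-CNT^{-\eta}\rho(z).
\end{equation}
The constant $C$ may depend on $q$ and $A$.
\end{lemma}

\begin{proof}
We may assume that $T$ is large. Let $D(\zeta)$ be the minimum of the linear forms $-\lambda\cdot\zeta$ and $n_i\cdot\zeta$, $i\in I$, so that $\cC=\{D>0\}$. Put
\[
Z_r=Y_r+w(t-r),\qquad E_\pm=\Big\{\min_{r\le T}D(Z_r)>\pm T^{1/4}\Big\}.
\]
We first claim that
\begin{equation}\label{eq:coupling}
\big|\bE^x[V(t-T,Y_T);E_\pm]-Q_Tf_{t-T}(z)\big|\le CNT^{-\eta}\rho(z).
\end{equation}

Divide $[0,T]$ into $n=\lceil T^{1/8}\rceil$ equal steps. By Lemma~\ref{lem:llt} and the Markov property, we can couple $Y$ and $W$ so that $\Phi(Y_r)+w(t-r)=z+W_r$ at all the division points, except with probability $Cn(T/n)^{-1/3}\le CT^{-1/6}$. By~\eqref{eq:tail}, except with probability $C/T$, both $Z$ and $W$ oscillate by at most $T^{15/32}$ on each step.

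Off these two events, $\sup_{r\le T}|Z_r-z-W_r|\le CT^{15/32}$. Then $E_\pm$ can differ from $\{z+W_{[0,T]}\subset\cC\}$ only if one of the finitely many linear forms has its minimum along $z+W$ in $[-CT^{15/32},CT^{15/32}]$. The minimum of a one-dimensional Brownian motion over $[0,T]$ has density at most $CT^{-1/2}$, so this has probability at most $CT^{-1/32}$.

Thus the two random variables whose expectations appear in~\eqref{eq:coupling} agree except with probability $CT^{-1/32}$. By~\eqref{eq:tail} and $\rho(z+\zeta)\le\rho(z)\rho(\zeta)$, both have $L^2$ norm at most $CN\rho(z)$. The claim follows from the Cauchy--Schwarz inequality.

For~\eqref{eq:upper}, apply (A1) with $\tau=T\wedge\inf\{r:D(Z_r)\le-T^{1/4}\}$. Off $E_-$, either $Y_\tau\notin\hK$ or $\lambda\cdot Z_\tau\ge T^{1/4}$. In both cases $V(t-\tau,Y_\tau)\le e^{-T^{1/4}}$ by (A2).

For~\eqref{eq:lower}, take $\tau=T$ in~\eqref{eq:fk} and restrict to $E_+\cap\{R_T\le T^{2/3}\}$. On this event $Y$ stays in $\Omega$ and $u(t-r,Y_r)\le CT^pe^{-T^{1/4}}$, so the exponential factor is at least $1-C/T$. By~\eqref{eq:tail} and Cauchy--Schwarz, the event $\{R_T>T^{2/3}\}$ costs at most $CN\rho(z)/T$.
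\end{proof}

\section{Estimates on the leading edge}\label{sec:edge}

When $b\ge2a>0$, a \emph{geometric partition} of $[a,b]$ is a sequence $a=T_0<\dots<T_n=b$ whose consecutive ratios lie in $[2,4]$. One always exists.

\subsection{Exact asymptotics in the diffusive zone}
For $b\in\R^d$, a superscript $b$ refers to the translated environment $g(\cdot+b)$. Translation replaces $\psi$, $\varrho$ and $\Phi$ by $\psi(\cdot+b)$, $\varrho(\cdot+b)$ and $\Phi^b=\Phi(\cdot+b)-b$. It does not affect $\lambda$, $w$, $\Sigma$ or any constant in Section~\ref{sec:prelim}.

\begin{proposition}\label{prop:outer}
Assume either that $\Omega=\hK$, or that $\Omega=K$, $-w\in\overline K$ and $F=\{0\}$. Let $u_0:\Omega\to[0,1]$ be invariant under translations by $F$ and not almost everywhere zero, and suppose that $u_0(x)\le Ae^{\lambda\cdot x-\epsilon|x'|}$ for some $A,\epsilon>0$. Let $u^b$ be the solution in $\Omega$ with data $u_0$ at time $0$. There is a continuous periodic function $\alpha>0$ such that
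\[
\lim_{t\to\infty}t^{(p+k)/2}\sup_b\big\|f^b_t-\alpha(b)G_t\big\|_\infty=0.
\]
\end{proposition}

\begin{proof}
By (A1) and~\eqref{eq:tail}, for all large $t$,
\begin{equation}\label{eq:apriori}
f_t(z)\le A_1e^{-|z'|/\sqrt t}.
\end{equation}

\emph{Step 1: comparison with the heat flow.} Consider any solution in $\Omega$ that satisfies~\eqref{eq:apriori} for $t\ge S$, where $S$ is large. Let $N(t)=t^{(p+k)/2}\|f_t\|_\infty$. For $t\ge2S$, take a geometric partition of $[S,t]$ and put
\[
E_j=f_{T_{j+1}}-Q_{T_{j+1}-T_j}f_{T_j}.
\]
If $|z'|\le\sqrt{T_j}\log^2T_j$, both parts of Lemma~\ref{lem:scale} apply with $q=0$; when $\Omega=K$ we use~\eqref{eq:local} here. Hence $|E_j(z)|\le CT_j^{-\eta-(p+k)/2}(N(T_j)+1)$. For the remaining $z$, \eqref{eq:apriori} gives $|E_j(z)|\le Ce^{-|z'|/2\sqrt{T_j}}$. Together these yield
\[
\mass{E_j}+T_j^{(p+k)/2}\|E_j\|_\infty\le CT_j^{-\eta/2}\big(N(T_j)+1\big).
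\]
Now $f_{T_m}-Q_{T_m-S}f_S=\sum_{j<m}Q_{T_m-T_{j+1}}E_j$. We bound the last term by its supremum norm, and the others by~\eqref{eq:smooth}, noting that $T_m-T_{j+1}\ge T_m/2$ for them. This gives
\begin{equation}\label{eq:telescope}
T_m^{(p+k)/2}\big\|f_{T_m}-Q_{T_m-S}f_S\big\|_\infty\le C\sum_{j<m}T_j^{-\eta/2}\big(N(T_j)+1\big).
\end{equation}
By~\eqref{eq:smooth} again and Gronwall's inequality,
\begin{equation}\label{eq:Nbound}
N(t)\le C\big(1+N(S)+\mass{f_S}\big)\qquad(t\ge2S).
\end{equation}
The constants depend on the solution only through $A_1$.

Apply this to $u^b$. Using~\eqref{eq:Nbound} for one value of $S$ shows that $N(t)$ is bounded for large $t$, uniformly in $b$. Then~\eqref{eq:telescope} shows, for all large $S$ and $t\ge2S$, that
\begin{equation}\label{eq:close}
t^{(p+k)/2}\big\|f^b_t-Q_{t-S}f^b_S\big\|_\infty\le CS^{-\eta/2}.
\end{equation}

\emph{Step 2: convergence.} Fix $S$ and let $t\to\infty$. In the integral defining $Q_{t-S}f_S^b(z)$, we may replace $q_{t-S}(z',\zeta')$ by $c_0G_t(z)h(\zeta')$. The error is $o(t^{-(p+k)/2})$ uniformly in $z$ and $b$, by Lemma~\ref{lem:cone}, \eqref{eq:apriori} and dominated convergence.

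Substitute $\zeta=\Phi^b(y)+wS$, so that $d\zeta=\varrho(y+b)\,dy$. Since $\zeta''-y''$ is bounded, we may also replace $\phi_{t-S}(z''-\zeta'')$ by $\phi_{t-S}(z''-y'')$, with an error of the same kind. As $\Omega$, $u_0$ and $\lambda\cdot x$ are invariant under $F$, we have $V^b(S,y)=V^{b+y''}(S,y')$. Also $\Phi^b(y)=\Phi^{b+y''}(y')+y''$. We obtain
\[
Q_{t-S}f_S^b(z)=G_t(z)\int_F\phi_{t-S}(z''-y'')\,a_S(b+y'')\,dy''+o(t^{-(p+k)/2}),
\]
where
\[
a_S(b)=c_0\int_{F^\perp}V^b(S,y)\,h\big(\Phi^b(y)+wS\big)\,\varrho(y+b)\,dy
\]
is continuous and periodic. The Gaussian averages of $a_S$ along $F$ converge, uniformly in $b$ and $z''$, to a continuous periodic function $\bar a_S(b)$. Indeed, this is clear for trigonometric polynomials, which are dense. By~\eqref{eq:close},
\[
\limsup_{t\to\infty}t^{(p+k)/2}\sup_b\big\|f^b_t-\bar a_S(b)G_t\big\|_\infty\le CS^{-\eta/2}.
\]
So $\bar a_S$ is uniformly Cauchy as $S\to\infty$, and its limit $\alpha\ge0$ has the stated property.

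\emph{Step 3: positivity.} Fix $b$ and a closed ball $B\subset\cC'$. For large $S$, let $\underline u$ be the solution that starts at time $S$ from the profile
\[
\underline f_S(z)=S^{-(p+k)/2}\one_B(z'/\sqrt S).
\]
These data are supported in $\Omega$ and satisfy $\underline u(S,\cdot)\le1$. The bound~\eqref{eq:apriori} holds for $t\ge S$ with $A_1$ independent of $S$, and the right side of~\eqref{eq:Nbound} is bounded independently of $S$. Hence $\underline f$ satisfies~\eqref{eq:close}. On the other hand, Lemma~\ref{lem:cone} gives
\[
Q_{t-S}\underline f_S=c_1G_t+o(t^{-(p+k)/2}),\qquad c_1=c_0\int_Bh>0.
\]
Fixing $S$ large enough, we get $\liminf_{t\to\infty}t^{(p+k)/2}\|\underline f_t\|_\infty>0$.

On the support of $\underline u(S,\cdot)$, the coordinate $y'$ stays in a compact subset of $\Omega$. Now $u^b(S,y)=u^{b+y''}(S,y')$, and $u^b(S,y')$ is positive, jointly continuous and periodic in $b$. So $u^b(S,\cdot)\ge c\,\underline u(S,\cdot)$ for some $c\in(0,1)$. Since $c\,\underline u$ is a subsolution of~\eqref{eq:kpp}, this inequality persists for $t\ge S$. Therefore $\alpha(b)>0$.
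\end{proof}

The logarithmic correction is the time shift that restores the amplitude of the profile to one. If $\tilde u(t,\cdot)=u(t+\sigma,\cdot)$, then
\begin{equation}\label{eq:shift}
\tilde f_t(z)=e^{\gamma\sigma}f_{t+\sigma}(z+w\sigma).
\end{equation}

\begin{corollary}\label{cor:match}
In the setting of Proposition~\ref{prop:outer}, let
\[
\sigma=\gamma^{-1}\log\big(T^{p+k/2}/\alpha(b)\big).
\]
There is $S=S(T)$ with $T^{9/10}\le S=o(T)$ such that $f^*=e^{\gamma\sigma}f^b_{T-S}(\cdot+w\sigma)$ satisfies $f^*\le CT^{p/2}$ and $\|f^*-h\|_S\to0$ as $T\to\infty$, uniformly in $b$.
\end{corollary}

\begin{proof}
We have $f^*=T^{p+k/2}G_{T-S}(\cdot+w\sigma)+o(T^{p/2})$, uniformly in $S\le T/2$. Let $S/T\to0$ so slowly that the error is $o(S^{p/2})$. Since $\sigma=o(\sqrt S)$, the function $S^{-p/2}f^*(\sqrt S\,y)$ is at most $C(1+|y|)^p$ and converges to $h(y)$ locally uniformly. This gives the claim.
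\end{proof}

\subsection{From the diffusive zone to the front}
We now run the iteration toward a fixed final time. We first show that an error which is small at a large scale remains small at all smaller scales.

\begin{lemma}\label{lem:stab}
Let $q\in\{p,p+1\}$, and let $V$ be admissible on $[t-S,t]$ with $f_{t-S}\le\delta\omega_{S,q}$. Then for $1\le T\le S$ and $s\in[t-T,t]$,
\[
f_s\le C\big(\delta+e^{-T^{1/5}}\big)\omega_{T,q}.
\]
\end{lemma}

\begin{proof}
By (A1) and~\eqref{eq:tail}, a bound by $\omega_{T,q}$ persists for a time $4T$, up to a constant factor. So it suffices to treat $s=t-T$ and $S\ge2T$. Take a geometric partition of $[T,S]$, and let $N_j=\sup f_{t-T_j}/\omega_{T_j,q}$. By~\eqref{eq:upper},
\[
f_{t-T_j}\le Q_{T_{j+1}-T_j}f_{t-T_{j+1}}+\big(CT_j^{-\eta}N_{j+1}+e^{-T_j^{1/4}}\big)\omega_{T_j,q}.
\]
Iterating this and using~\eqref{eq:weight} gives
\[
N_j\le C\delta+Ce^{-T^{1/5}}+C\sum_{i\ge j}T_i^{-\eta}N_{i+1}.
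\]
Gronwall's inequality, applied from $j=n$ down to $j=0$, completes the proof.
\end{proof}

Choosing $T$ to grow slowly, we deduce that for any sequence of admissible functions with $S\to\infty$ (and arbitrary $t$),
\begin{equation}\label{eq:stab}
\|f_{t-S}\|_S\to0\quad\Longrightarrow\quad\sup_{s\in[t-1,t]}\|f_s\|_1\to0.
\end{equation}

\begin{proposition}\label{prop:inner}
Assume either that $\Omega=\hK$, or that $\Omega=K$ and $w\in\overline K$. There is a unique solution $U^\Omega$ in $\Omega$, defined for all times, whose profile satisfies $\|f_{-T}-h\|_T\to0$ as $T\to\infty$. For $T\ge1$,
\begin{equation}\label{eq:inner}
f_{t-T}\le C\omega_{T,p},\qquad\|f_{t-T}-h\|_T\le CT^{-\eta},
\end{equation}
for $t=0$ if $\Omega=K$, and uniformly in $t\in\R$ if $\Omega=\hK$.
\end{proposition}

\begin{proof}
Uniqueness follows from~\eqref{eq:stab} applied to $|V_1-V_2|$. For existence, let $D$ be as in the proof of Lemma~\ref{lem:scale}, and let $u^S$ start at time $-S$ from the profile
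\[
f_{-S}(z)=h(z)\,\one\{D(z)>S^{1/4},\ |z|<S^{2/3}\}.
\]
For large $S$ these data are supported in $\Omega$, by~\eqref{eq:local}, and $u^S(-S,\cdot)\le1$. Since $h$ is continuous and homogeneous, $\delta_S:=\|f_{-S}-h\|_S\to0$.

Fix $t$ as in the statement, and let $S\ge2|t|$. Since $h\le C|z|^p$, Lemma~\ref{lem:stab} with $q=p$ gives $f_s\le C\omega_{T,p}$ for $s\in[t-T,t]$ and $1\le T\le S+t$. In particular, the second bound in~\eqref{eq:inner} needs proof only for large $T$. For $S\ge4T$, take a geometric partition of $[T,S+t]$ and put
\[
E_j=f_{t-T_j}-Q_{T_{j+1}-T_j}f_{t-T_{j+1}}.
\]
If $|z|\le T_j^{2/3}$, then $V\le CT_j^p$ on the tube of Lemma~\ref{lem:scale}, and $\Omega$ coincides with $\hK$ there by~\eqref{eq:local}. So $|E_j(z)|\le CT_j^{-\eta}\omega_{T_j,p}(z)$. If $|z|>T_j^{2/3}$, then $|E_j(z)|\le C\omega_{T_j,p}(z)\le CT_j^{-1/6}\omega_{T_j,p+1}(z)$. Hence $\|E_j\|_{T_j}\le CT_j^{-\eta}$. Because $Q_rh=h$,
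\[
f_{t-T}-h=Q_{S+t-T}(f_{-S}-h)+\sum_jQ_{T_j-T}E_j,
\]
and~\eqref{eq:weight} yields $\|f_{t-T}-h\|_T\le C(\delta_S+T^{-\eta})$.

Now apply~\eqref{eq:stab} to the difference of two of the solutions $u^S$, starting from time $-T$ with $T\to\infty$. It shows that $u^S$ converges locally uniformly as $S\to\infty$. The limit is a solution and satisfies~\eqref{eq:inner}.
\end{proof}

\section{Proof of the Main Results}\label{sec:proofs}

We begin with the F-KPP equation, which needs only the results of Section~\ref{sec:edge}.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:wave}}]
We replace $w$ by $-w$, and hence $\lambda$ by $-\lambda$. Thus $-w\in\overline K$, and the notation agrees with that of the previous sections.

(1) Let $U=U^{\hK}$. Taking $T=1+|z|^2$ in~\eqref{eq:inner} gives $f_t(z)=h(z)+O((1+|z|)^{p-2\eta})$ for all $t$. Since $\Phi(x)-x$ is bounded and $h$ is continuous and homogeneous, this is the stated asymptotic behavior. Conversely, that behavior implies $\|f_{-T}-h\|_T\to0$, which gives uniqueness.

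If $j\in\Z^d$ and $\hK+j=\hK$, put $\sigma=\lambda\cdot j/\gamma$. Translation by $j-\sigma w$ preserves $\cC$, $h$ and $\lambda\cdot z$. So $U(t-\sigma,x+j)$ is a solution with the same asymptotic behavior, and it equals $U(t,x)$.

(2) Proposition~\ref{prop:outer} applies with $\Omega=K$, $F=\{0\}$ and $k=d$. Take $b=0$, and take $\sigma$ and $S$ from Corollary~\ref{cor:match}. Put $t_1=T-\sigma$, which is $\tau(T)$ with $s_\infty=\gamma^{-1}\log\alpha(0)$. Let $\tilde u(t,\cdot)=u(t+\sigma,\cdot)$. By~\eqref{eq:shift}, $\tilde f_{t_1-S}=f^*$.

Let $\hat u$ be the solution in $\hK$ that agrees with $\tilde u$ at time $t_1-S$. At that time, the profiles of both $\hat u$ and $U$ are within $o(1)$ of $h$ in the norm $\|\cdot\|_S$. By~\eqref{eq:stab}, $\|\hat f_{t_1}-f^U_{t_1}\|_1\to0$.

By~\eqref{eq:locality}, \eqref{eq:local} and~\eqref{eq:tail}, we have $0\le\hat f_{t_1}-\tilde f_{t_1}\le CT^{p/2}e^{-cT}$ on $\{|z|\le T^{2/3}\}$. Elsewhere this difference is at most $CT^{p/2}=o(|z|^{p+1})$. Altogether,
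\[
|u(T,x)-U(t_1,x)|\le o(1)\,(1+|z|)^{p+1}e^{\lambda\cdot z},\qquad z=x+wt_1,
\]
uniformly in $x$. This proves the convergence.

Together with~\eqref{eq:inner}, the last bound gives $u(T,x_0-(t_1+r)w)\le C(1+r)^{p+1}e^{-\gamma r}$ for $r\ge0$, which is the upper bound on the level set. For the lower bound, part (1) provides a ball $B\subset\cC$ such that $U(t,z-wt)\ge c$ for all $z\in B$ and all $t$. As $U$ is a supersolution of the heat equation in $\hK=\hK+\R w$, it follows that $\inf_tU(t,x_0-wt)>0$.
\end{proof}

For the maximum, we need to express $U^K$ in terms of the particles. We use McKean's formula~\cite{McKean}: every solution in $K$ satisfies
\[
1-u(s,x)=\E^x\prod_{v\in\cN_t}\big(1-u(s-t,X_t^{(v)})\big).
\]

\begin{proposition}\label{prop:Theta}
Let $w\in\partial\cW\cap\overline K$. Then $\Theta_t$ converges in probability to a finite limit $\Theta$, which is almost surely positive on the event of survival, and
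\[
1-U^K(s,x)=\E^x\exp(-e^{\gamma s}\Theta)\qquad(s\in\R,\ x\in K).
\]
\end{proposition}

\begin{proof}
Write $U=U^K$, and let $V$ be its normalization. Fix $s$. The process
\[
\Pi_t(s)=\prod_{v\in\cN_t}\big(1-U(s-t,X_t^{(v)})\big)
\]
is a bounded martingale with mean $1-U(s,x)$. With $z=y-wt$, we have $U(s-t,y)=e^{\gamma s}\psi(y)e^{\lambda\cdot z}V(s-t,y)$. We claim that, as $t\to\infty$, uniformly in $y$,
\begin{equation}\label{eq:small}
|V(s-t,y)-h(z)|+(UV)(s-t,y)=o(1)\,\omega_{t,p+1}(z).
\end{equation}
For the first term this follows from~\eqref{eq:inner}. For the second, there are three cases. If $|z|>t^{2/3}$, then $V\le C\omega_{t,p}=o(\omega_{t,p+1})$. If $\lambda\cdot z>-t^{1/4}$, then $h=o(\omega_{t,p+1})$, and so the same holds for $V$. In the remaining case $U\le Ct^pe^{-t^{1/4}}$. This proves~\eqref{eq:small}.

Next we show that
\[
\Xi_t=\sum_{v\in\cN_t}\psi\big(X_t^{(v)}\big)e^{\lambda\cdot(X_t^{(v)}-wt)}\,\omega_{t,p+1}\big(X_t^{(v)}-wt\big)
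\]
is tight. Let $A_R$ be the event that $\lambda\cdot(X_r^{(v)}-wr)<R$ for all particles at all times. Without the factor $\omega_{t,p+1}$, the sum is a nonnegative supermartingale. Hence $\P^x(A_R^c)\le\psi(x)e^{\lambda\cdot x-R}$.

Put $t_*=-R/\gamma$. For $a\in[t_*-t,t_*]$, let $a'=a-t_*+t$ and
\[
V_R(a,y)=\bE^y\big[\omega_{t,p+1}(Y_{a'}-wt);\ Y_r+w(a-r)\in\cC\text{ for all }r\le a'\big].
\]
By~\eqref{eq:mto}, $\E^x[\Xi_t;A_R]\le\psi(x)e^{\lambda\cdot x}V_R(t_*,x)$. The function $V_R$ is admissible, by the strong Markov property, and its profile at time $t_*-t$ is at most $C_R\,\omega_{t,p+1}$. Lemma~\ref{lem:stab} with $T=1$ bounds $V_R(t_*,x)$ independently of $t$. So $\Xi_t$ is tight, and hence so is $\Theta_t\le C\Xi_t$.

By~\eqref{eq:small}, in probability,
\[
\sum_vU\big(s-t,X_t^{(v)}\big)-e^{\gamma s}\Theta_t\to0,\qquad\sum_vU\big(s-t,X_t^{(v)}\big)^2\to0.
\]
Therefore $\Pi_t(s)-\exp(-e^{\gamma s}\Theta_t)\to0$ in probability. Taking $s=0$ shows that $\Theta_t$ converges to $\Theta=-\log\Pi_\infty(0)$, which is finite by tightness. Then $\Pi_\infty(s)=\exp(-e^{\gamma s}\Theta)$, and the formula for $U$ follows.

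It remains to prove positivity. The function $\chi(x)=\P^x(\Theta>0)=\lim_{s\to\infty}U(s,x)$ is a positive stationary solution of~\eqref{eq:kpp}. Choose $R$ so that the principal Dirichlet eigenvalue of $-\frac12\Delta$ in a ball of radius $R$ is less than $\frac12\min g$. Consider such a ball with closure in $K$, and let $\varphi$ be the eigenfunction, with maximum $1$. Let $\epsilon>0$ be the largest number with $\epsilon\varphi\le\chi$. If $\epsilon<\frac12$, then $\Delta(\chi-\epsilon\varphi)<0$ at a point of contact, which is impossible. So $\chi\ge\frac12$ at the center of the ball.

Since $\chi$ is superharmonic and $K+K\subset K$, it follows that for each $\delta>0$ we have $\chi\ge c_\delta>0$ at all points at distance at least $\delta$ from $\partial K$. Letting $s\to\infty$ in $\Pi_t(s)$ shows that the conditional probability of $\{\Theta=0\}$, given the process up to time $t$, is $\prod_v(1-\chi(X_t^{(v)}))$. On $\{\Theta=0\}$ this tends to $1$ almost surely. On that event, therefore, all particles are within $\delta$ of $\partial K$ at all large integer times.

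A particle within $\delta$ of $\partial K$ has, on average, at most $C\delta e^{\max g}$ descendants one time unit later. For small $\delta$ this is less than $1$. So the process dies out almost surely on $\{\Theta=0\}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:law}}]
Let $F=\{z:e\cdot z=0,\ n_i\cdot z=0\text{ for }i\in I\}$. It has codimension $k$, because $e\cdot w\ne0=n_i\cdot w$. By~\eqref{eq:kkt}, $\cC+F=\cC$. Since all $\mu_i>0$, \eqref{eq:kkt} also gives $\lambda\cdot x\ge\epsilon|x'|$ on $\hK\cap\{e\cdot x>0\}$, for some $\epsilon>0$. So Proposition~\ref{prop:outer} applies with $\Omega=\hK$ and $u_0=\one\{e\cdot x>0\}$. Let $\alpha$ be the resulting function.

Fix $y$, and put $a=(m_T+y)/v^*$. Let $u^K$ and $u^{\hK}$ be the solutions in $K$ and $\hK$ that start at time $-a$ from $\one\{e\cdot(x-aw)>0\}$. By McKean's formula,
\[
\P^x(M_T>m_T+y)=u^K(T-a,x).
\]
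With $b=aw$ we have $u^{\hK}(t-a,x+b)=u^b(t,x)$, and the profiles agree: $f^{\hK}_{t-a}=f^b_t$. Take $\sigma$ and $S$ from Corollary~\ref{cor:match}, and let tildes denote the time shift by $\sigma$. Since $\gamma=\lambda^*v^*$,
\[
t_1:=T-a-\sigma=\gamma^{-1}\log\alpha(aw)-y/v^*,
\]
which is bounded in $T$. By~\eqref{eq:shift}, $\tilde f^{\hK}_{t_1-S}=f^*$.

We now pass from $\hK$ to $K$ at time $t_1-S$. If $|z|\le S^{2/3}$, the corresponding starting point of $Y$ is $wS+O(S^{2/3})$. By~\eqref{eq:local}, $Y$ can meet $\hK\setminus K$ by time $T$ only if $R_T\ge cS$. The normalization of $\tilde u^{\hK}$ is at most $Ce^{\gamma\sigma}$ at its initial time. Hence~\eqref{eq:locality} and~\eqref{eq:tail} give
\[
0\le f^*(z)-\tilde f^K_{t_1-S}(z)\le CT^{p+k/2}e^{-cS^2/T}.
\]
If $|z|>S^{2/3}$, the same difference is at most $CT^{p/2}=o(\omega_{S,p+1}(z))$, as $S\ge T^{9/10}$. Therefore $\|\tilde f^K_{t_1-S}-h\|_S\to0$.

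The profile of $U^K$ has the same property, by~\eqref{eq:inner}. So~\eqref{eq:stab} gives $\tilde u^K(t_1,x)-U^K(t_1,x)\to0$. Now $\tilde u^K(t_1,x)=\P^x(M_T>m_T+y)$ and $e^{\gamma t_1}=\nu(m_T+y)e^{-\lambda^*y}$. Proposition~\ref{prop:Theta} completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:angle}}]
(1) Since $\gamma$ is even, replacing $w$ by $-w$ reverses $\lambda$ and preserves $\Sigma$. By~\eqref{eq:theta}, $\theta(-w)=\pi-\theta(w)$.

(2) Here $\gamma(\lambda)=\gamma_1(\lambda_1)+\frac12\lambda_2^2$, where $\gamma_1$ is the eigenvalue of the one-dimensional problem. So $w=(\gamma_1',\lambda_2)$ and $\Sigma=\operatorname{diag}(\gamma_1'',1)$, with derivatives evaluated at $\lambda_1$. The normal $n$ is proportional to $(-\lambda_2,\gamma_1')$. Hence
\begin{equation}\label{eq:layer}
|\cos\theta|=\frac{|\lambda_2|\,|\lambda_1\gamma_1''-\gamma_1'|}{\sqrt{\big(\lambda_2^2\gamma_1''+(\gamma_1')^2\big)\big(\lambda_1^2\gamma_1''+\lambda_2^2\big)}}\,.
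\end{equation}
The wall is a coordinate axis exactly when $\lambda_1\lambda_2=0$, and then~\eqref{eq:layer} vanishes. For the converse, it suffices by evenness to prove that
\begin{equation}\label{eq:convex}
s\gamma_1''(s)>\gamma_1'(s)\qquad\text{for }s>0.
\end{equation}

The Hill operator $-d^2/dx^2+2(\gamma_1(0)-g)$ has spectrum starting at $0$. Let $\kappa(\mu)$ be its quasimomentum at spectral parameter $\mu$, so that $2\cos\kappa(\mu)$ is the trace of the monodromy matrix. We use two classical facts.
\begin{itemize}
\item (Marchenko and Ostrovskii~\cite{MO}.) The function $\kappa$ has an analytic branch on $\mathbb C\setminus[0,\infty)$ that maps the upper half-plane into the open first quadrant, and $(-\infty,0)$ onto the positive imaginary axis.
\item (Borg~\cite{Borg}.) If the spectrum has no gaps, then the potential is constant.
\end{itemize}
By the first fact, $\kappa^2$ is a Herglotz function whose representing measure $\varsigma$ is carried by $[0,\infty)$. For $\mu<0$, therefore,
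\[
(\kappa^2)''(\mu)=2\int(r-\mu)^{-3}\,d\varsigma(r).
\]
If $\varsigma=0$, then $\kappa^2$ is a positive multiple of $\mu$. The spectrum then has no gaps, and $g$ is constant, contrary to our assumption. So $(\kappa^2)''>0$ on $(-\infty,0)$.

At $\mu=2(\gamma_1(0)-\gamma_1(s))$ we have $\kappa=is$, since $e^{sx}\psi_s(x)$ is a Floquet solution. Hence $s^2$, as a function of $E=\gamma_1(s)$, has negative second derivative. That derivative equals $2(\gamma_1'-s\gamma_1'')/(\gamma_1')^3$, which proves~\eqref{eq:convex}.

(3) Let $\gamma_L$ be the one-dimensional eigenvalue for the $L$-periodic potential $\cos(2\pi x/L)$. For $E\ge1$ put
\[
\beta_E(y)=\sqrt{2(E-\cos2\pi y)},\qquad\Lambda(E)=\int_0^1\beta_E,\qquad s_0=\Lambda(1)>0.
\]
For $E>1$, the function $\varphi(x)=\exp\int_0^x\beta_E(y/L)\,dy$ is $e^{\Lambda(E)x}$ times an $L$-periodic function. It satisfies $\frac12\varphi''+\cos(2\pi x/L)\varphi=(E+O(1/L))\varphi$. By the maximum principle, $\gamma_L(\Lambda(E))\to E$ as $L\to\infty$. Also $\gamma_L(0)\to1$, by the Rayleigh formula. Since $\gamma_L$ is even and convex, $\gamma_L\to1$ on $[0,s_0]$ and $\gamma_L'\to0$ on $[0,s_0)$.

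Suppose that $\gamma_L''\le M$ on $[s_0/2,2s_0]$ for all large $L$. Then $\gamma_L'(s_0)\to0$, and Taylor's formula gives $E-1\le\frac M2(\Lambda(E)-s_0)^2$ for $E$ close to $1$. But $\Lambda(E)-s_0=o(\sqrt{E-1})$ by bounded convergence, a contradiction.

So there are a sequence $L\to\infty$ and points $\lambda_1\in[s_0/2,2s_0]$ along which $\gamma_L''(\lambda_1)\to\infty$. The values $\gamma_L(\lambda_1)$ and $\gamma_L'(\lambda_1)$ stay bounded, by convexity and $|\gamma_L(s)-s^2/2|\le1$. Choose $A>1$ so large that
\[
\lambda_2^2:=2\big(A+\gamma_L(\lambda_1)-\lambda_1\gamma_L'(\lambda_1)\big)\ge1
\]
along the sequence. For the rate $A+\cos(2\pi x_1/L)$, this choice of $\lambda_2$ makes $\gamma(\lambda)=\lambda\cdot\nabla\gamma(\lambda)$, so $w=\nabla\gamma(\lambda)\in\partial\cW$. Take the wall parallel to $w$. Then~\eqref{eq:layer} shows that $|\cos\theta|\to1$.

Brownian scaling turns this rate into $L^2(A+\cos2\pi x_1)$ without changing $\theta$. Rotating the wall to a coordinate axis moves $\theta$ continuously to $\pi/2$. In view of part (1), every $\theta\in(0,\pi)$ is attained.
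\end{proof}

Each $w$ in Theorem~\ref{thm:angle} does occur in Theorem~\ref{thm:law}. Indeed, let $e$ be a positive multiple of $\lambda(w)-\mu n$ for any $\mu>0$. Then $w$ is the maximizer, by convexity, and $e$ is nondegenerate.

\section{Extensions}\label{sec:ext}

\subsection{Interfaces without killing}
The wall may be replaced by any poorer periodic medium. Let $g_-$ be continuous and $\Z^d$-periodic, with $0<g_-<g$. Let $g_\Omega$ equal $g$ on $\Omega$ and $g_-$ elsewhere, and consider mild solutions of
\begin{equation}\label{eq:soft}
\partial_tu=\tfrac12\Delta u+g_\Omega(x)\,u(1-u)\qquad\text{in }\R^d.
\end{equation}
This is the F-KPP equation of a BBM with a bounded positive branching rate and no deaths.

\begin{theorem}\label{thm:soft}
Theorem~\ref{thm:wave} holds, with the same exponent $p(-w)$, when $u$ solves~\eqref{eq:soft} with $\Omega=K$ and $U$ solves~\eqref{eq:soft} with $\Omega=\hK$. In particular, every coefficient in $(2,\infty)$ occurs in the plane, for two periodic media glued along a line.
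\end{theorem}

\begin{proof}
Let ``solution in $\Omega$'' now mean a solution of~\eqref{eq:soft}. In~\eqref{eq:fk} the restriction on the path disappears, and the integrand $gu$ becomes $g_\Omega u+g-g_\Omega$. With $c_1=\min(g-g_-)>0$, we redefine admissibility by dropping the first half of (A2) and strengthening (A1) to
\[
V(t,x)\le\bE^x\Big[V(t-\tau,Y_\tau)\exp\Big(-c_1\int_0^\tau\one\{Y_r\notin\hK\}\,dr\Big)\Big].
\]
Normalized solutions and their absolute differences are again admissible.

The proof of~\eqref{eq:lower} is unchanged, since it uses only paths inside $\Omega$. The bound~\eqref{eq:locality} holds because $g_K\le g_{\hK}$, with equality off $\hK\setminus K$.

For~\eqref{eq:upper}, stop the path only when $\lambda\cdot Z_r\ge T^{1/4}$; stopped paths contribute at most $e^{-T^{1/4}}$. An unstopped path outside $E_-$ has $n_i\cdot Y_r\le-T^{1/4}$ for some $i\in I$ and $r\le T$. Such a path spends time at least $T^{1/4}$ outside $\hK$, unless $Z$ oscillates by $cT^{1/4}$ in some time window of length $T^{1/4}$. The latter event has probability at most $CTe^{-cT^{1/4}}$, by~\eqref{eq:tail}. By Cauchy--Schwarz, these paths contribute at most $CN\rho(z)/T$. So Lemma~\ref{lem:scale} holds.

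The proofs of Proposition~\ref{prop:outer} (for $F=\{0\}$ and $b=0$), of the rest of Section~\ref{sec:edge}, and of Theorem~\ref{thm:wave} use only these facts, the comparison principle, and the positivity and continuity of solutions. They apply verbatim.
\end{proof}

\subsection{Remaining cases}
We have not treated degenerate directions in Theorem~\ref{thm:law}, where the endpoint of an extremal trajectory is no longer confined to an edge of $\cC$. Theorem~\ref{thm:wave} is for a fixed direction, and does not describe the crossover between a wall and the interior. Finally, a reflecting wall or a favorable interface may bind the front and change its speed, and our results do not cover these situations.

\appendix
\section{Proof of Lemma~\ref{lem:llt}}\label{app}

We use the spectral method of Nagaev and Guivarc'h. Write $Y_t=\lfloor Y_t\rfloor+\{Y_t\}$, with $\lfloor Y_t\rfloor\in\Z^d$ and $\{Y_t\}\in[0,1)^d$. On bounded measurable functions on $[0,1)^d$, define
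\[
P_\xi f(x)=\bE^x\big[e^{i\xi\cdot\lfloor Y_1\rfloor}f(\{Y_1\})\big].
\]
This family is analytic in $\xi\in\mathbb C^d$. By periodicity, $P_\xi^nf(x)=\bE^x[e^{i\xi\cdot\lfloor Y_n\rfloor}f(\{Y_n\})]$.

Since the drift is bounded, the density of $Y_1$ is at least some $c>0$ on $[0,2)^d$, for all $x\in[0,1)^d$. This has two consequences. First, $P_0$ has a spectral gap, by Doeblin's condition. Second, $\|P_\xi\|\le1-2c+c|1+e^{i\xi_j}|$ for real $\xi$ and each $j$, so that
\begin{equation}\label{eq:gap}
\|P_\xi\|\le1-c|\xi|^2\qquad\text{for }\xi\in[-\pi,\pi]^d.
\end{equation}

For real $\zeta$, the function $e^{\zeta\cdot x}\psi_{\lambda+\zeta}(x)/\psi(x)$ is an eigenfunction of $P_{-i\zeta}$ with eigenvalue $e^{\gamma(\lambda+\zeta)-\gamma}$. By analytic perturbation theory~\cite{Kato}, for small $\xi$ the leading eigenvalue of $P_\xi$ is therefore
\[
r(\xi)=e^{\gamma(\lambda+i\xi)-\gamma}=\exp\big(i\xi\cdot w-\tfrac12\xi\cdot\Sigma\xi+O(|\xi|^3)\big),
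\]
and for $\|f\|_\infty\le1$,
\[
P_\xi^nf(x)=r(\xi)^n\Big(\int_{[0,1)^d}f\varrho+O(|\xi|)\Big)+O(e^{-cn}).
\]
Comparing $r(\xi)$ with~\eqref{eq:gap} shows that $\Sigma$ is positive definite.

Let $\mathsf g_n$ be the centered Gaussian density with covariance $n\Sigma$. Fourier inversion on $[-\pi,\pi]^d$, with~\eqref{eq:gap} used away from $\xi=0$, gives
\[
\bP^x(Y_n\in j+A)=\mathsf g_n(j-nw)\int_A\varrho+O\big(n^{-(d+1)/2}\big),
\]
uniformly in $x\in[0,1)^d$, $j\in\Z^d$ and Borel sets $A\subset[0,1)^d$. Sum the errors over $|j-nw|\le\sqrt n\log n$, and use~\eqref{eq:tail} for the remaining $j$. It follows that the law of $\Phi(Y_n)$ is within total variation distance $Cn^{-1/2}\log^dn$ of the measure $\mathsf g_n(\lfloor y\rfloor-nw)\,dy$.

Changing the argument of $\mathsf g_n$ by a bounded amount alters this measure by $O(n^{-1/2})$ in total variation. This proves the lemma for integer times, and for all $x$ by periodicity. For general $t$, apply the Markov property at time $t-\lfloor t\rfloor$, at which the displacement has bounded mean. \qed

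\begin{thebibliography}{99}

\bibitem{AL} M.~Avellaneda and F.-H.~Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.} 40 (1987), 803--847.

\bibitem{BS} R.~Ba\~nuelos and R.~G.~Smits. Brownian motion in cones. \emph{Probab. Theory Related Fields} 108 (1997), 299--319.

\bibitem{BG} H.~Berestycki and C.~Graham. Reaction-diffusion equations in the half-space. arXiv:2007.13909.

\bibitem{BGKM} J.~Berestycki, C.~Graham, Y.~H.~Kim and B.~Mallein. KPP traveling waves in the half-space. arXiv:2305.17057.

\bibitem{Borg} G.~Borg. Eine Umkehrung der Sturm--Liouvilleschen Eigenwertaufgabe. \emph{Acta Math.} 78 (1946), 1--96.

\bibitem{Bramson} M.~Bramson. Convergence of solutions of the Kolmogorov equation to travelling waves. \emph{Mem. Amer. Math. Soc.} 44 (1983), no.~285.

\bibitem{DW} D.~Denisov and V.~Wachtel. Random walks in cones. \emph{Ann. Probab.} 43 (2015), 992--1044.

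\bibitem{Ducrot} A.~Ducrot. On the large time behaviour of the multi-dimensional Fisher--KPP equation with compactly supported initial data. \emph{Nonlinearity} 28 (2015), 1043--1076.

\bibitem{FG} M.~Freidlin and J.~G\"artner. On the propagation of concentration waves in periodic and random media. \emph{Soviet Math. Dokl.} 20 (1979), 1282--1286.

\bibitem{Gartner} J.~G\"artner. Location of wave fronts for the multi-dimensional K-P-P equation and Brownian first exit densities. \emph{Math. Nachr.} 105 (1982), 317--351.

\bibitem{HNRR} F.~Hamel, J.~Nolen, J.-M.~Roquejoffre and L.~Ryzhik. The logarithmic delay of KPP fronts in a periodic medium. \emph{J. Eur. Math. Soc.} 18 (2016), 465--505.

\bibitem{HW} Y.~Hu and Z.~Wang. Logarithmic upper bounds and axial front selection for spatially periodic lattice Fisher--KPP equations. arXiv:2610.06381.

\bibitem{Kato} T.~Kato. \emph{Perturbation Theory for Linear Operators}. Springer, 1995.

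\bibitem{LS} S.~P.~Lalley and T.~Sellke. A conditional limit theorem for the frontier of a branching Brownian motion. \emph{Ann. Probab.} 15 (1987), 1052--1061.

\bibitem{LTZ} E.~Lubetzky, C.~Thornett and O.~Zeitouni. Maximum of Branching Brownian motion in a periodic environment. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 58 (2022).

\bibitem{MM} B.~Mallein and P.~Mi{\l}o\'s. Maximal displacement of a supercritical branching random walk in a time-inhomogeneous random environment. \emph{Stochastic Process. Appl.} 129 (2019), 3239--3260.

\bibitem{MO} V.~A.~Marchenko and I.~V.~Ostrovskii. A characterization of the spectrum of Hill's operator. \emph{Math. USSR-Sb.} 26 (1975), 493--554.

\bibitem{McKean} H.~P.~McKean. Application of Brownian motion to the equation of Kolmogorov--Petrovskii--Piskunov. \emph{Comm. Pure Appl. Math.} 28 (1975), 323--331.

\bibitem{NRR} J.~Nolen, J.-M.~Roquejoffre and L.~Ryzhik. Convergence to a single wave in the Fisher-KPP equation. \emph{Chinese Ann. Math. Ser. B} 38 (2017), 629--646.

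\bibitem{RRR} J.-M.~Roquejoffre, L.~Rossi and V.~Roussier-Michon. Sharp large time behaviour in $N$-dimensional Fisher-KPP equations. arXiv:1903.11274.

\bibitem{Shabani} B.~Shabani. Logarithmic Bramson correction for multi-dimensional periodic Fisher-KPP equations. arXiv:1910.08178.

\end{thebibliography}

\end{document}
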